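\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\hvol}{\widehat{\operatorname{vol}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Supp}{Supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{Cor}[theorem]{Corollary}
\newtheorem{Prop}[theorem]{Proposition}
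\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\newtheorem{Remark}[theorem]{Remark}
\newtheorem{Example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{A Szpiro inequality for stable pairs and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using normalized volumes, we define the \emph{thickness} of a fiber in a one-parameter family of stable pairs.
When the generic fiber is log smooth and klt, we bound the total thickness of the degenerate fibers linearly in the CM degree, with a constant that is polynomial in the volume.
This extends Szpiro's inequality to every dimension, and it bounds local Cartier indices polynomially in the invariants of the family.
We then show that there is no polynomial bound in terms of the fiber alone: a smoothable stable variety of volume at most $v$ can have Cartier index $\exp(v^{1-o(1)})$.
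\end{abstract}

\maketitle

\section{Introduction}

Let $f\colon \cX\to B$ be a generically smooth family of stable curves over a smooth projective curve.
Near a node of a fiber, the family has the form $xy=t^k$, and $k$ is called the thickness of the node.
Two classical inequalities control the sum $\delta$ of these thicknesses.
The slope inequality of Cornalba--Harris and Xiao \cite{CH88,Xia87} gives $\delta\le 5K_{\cX/B}^2$.
Szpiro's inequality, in the higher genus form of \cite{Bea02}, bounds $\delta$ linearly in the genus of $B$ and the number of singular fibers.

In higher dimension, stable pairs of fixed dimension, volume and coefficients form a bounded family \cite{Ale94,HMX18}, and they have a projective moduli space \cite{KP17,Kol23}.
These results do not say how singular a degeneration can be.
The basic invariant is the Cartier index, which decides which pluricanonical systems can embed the limit.
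Determining the possible singularities is already a hard problem for surfaces, see \cite[\S~1]{RU19}.

In this paper we approach the question from two sides.
First, we look for an analog of the inequalities above.
There is no local normal form for a stable degeneration, so we measure its singularities with Li's normalized volume $\hvol$ \cite{Li18}.
If $f\colon(\cX,\Delta)\to B$ is a stable family of relative dimension $n$ with klt generic fiber, the \emph{thickness} of $f$ at $b\in B$ is
\[
\tau(b)\coloneqq \sup_{x\in \cX_b}\left(\frac{(n+1)^{n+1}}{\hvol(x,\cX,\Delta)}\right)^{1/n},
\]
where $x$ runs over the closed points of the fiber.
A point of the form $x_0\cdots x_n=t^k$ away from $\Delta$ contributes exactly $k$.
By a theorem of Xu and Zhuang, every $\bQ$-Cartier Weil divisor on $\cX$ has Cartier index at most $\tau(b)^n$ at each point of $\cX_b$.

\begin{theorem}\label{thm main}
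For every $n\ge 1$ there is an effective constant $C=C(n)$ with the following property.
Let $f\colon(\cX,\Delta)\to B$ be a stable family of relative dimension $n$ over a smooth projective curve.
Assume that the generic fiber is log smooth and klt of volume $v$, and let $q$ be a positive integer such that $q\Delta$ is integral.
Let $S\subset B$ be the set of points at which $f$ is not log smooth.
Then
\[
\sum_{b\in S}\tau(b)\le C\,q^{n+4}\,(q^{n+1}v)^{2n+6}\,(K_{\cX/B}+\Delta)^{n+1}.
\]
\end{theorem}

The last factor is the degree of the CM line bundle.
The exponent $1/n$ in the definition of $\tau$ cannot be increased, see Example~\ref{ex sharp}.
Together with the Arakelov inequality of Viehweg and Zuo, Theorem~\ref{thm main} gives a Szpiro inequality for canonically polarized manifolds.

\begin{Cor}\label{cor szpiro}
Let $f\colon\cX\to B$ be a generically smooth family of stable varieties of dimension $n$ and volume $v$, over a smooth projective curve of genus $g$.
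Let $S$ be the set of points with singular fiber, and assume that $\chi\coloneqq 2g-2+|S|$ is positive.
Then
\[
\sum_{b\in S}\tau(b)\le C(n)\,v^{2n+7}\chi .
\]
In particular, the Cartier index of $K_\cX$ at any point is at most $(C(n)\,v^{2n+7}\chi)^n$.
\end{Cor}

Second, we ask whether the index of a stable limit is polynomial in $v$ alone.
This fails by a wide margin.
We call a stable variety \emph{smoothable} if it is a fiber of a generically smooth stable family.

\begin{theorem}\label{thm lower}
For every $n\ge2$ there is $c=c(n)>0$ such that the following holds for all large $v$.
\begin{enumerate}
\item There is a smoothable stable variety of dimension $n$ and volume at most $v$ whose Cartier index is at least $\exp\big(cv/(\log v)^5\big)$.
\item There is a smoothable stable variety $X$ of dimension $n$ and volume at most $v$ whose Cartier index at one point is at least $\exp(cv^{1/3})$.
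Moreover, every generically smooth stable family $\cX\to B$ over a smooth projective curve that has $X$ as a fiber satisfies $K_{\cX/B}^{n+1}\ge\exp(cv^{1/3})$.
\end{enumerate}
For $n=2$, these varieties are normal and have only Wahl singularities.
\end{theorem}

Thus, the moduli space has boundary points that can be reached from the interior only along curves of superpolynomial CM degree.

Our results have three limitations.
Theorem~\ref{thm main} does not cover singular generic fibers or boundaries with coefficient one.
We do not expect its power of $v$ to be optimal.
Finally, Theorem~\ref{thm lower} gives only lower bounds, and we do not determine the exact growth of the index.

\subsection{Structure of the paper}
In \S~\ref{sec prelim} we collect the tools that we need.
In \S~\ref{sec disc} we use Chow forms to attach an integer $h_b\ge0$ to each $b\in B$, which plays the role of the order of a discriminant.
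The semipositivity of pluricanonical direct images bounds $\sum h_b$ by the CM degree.
In \S~\ref{sec izumi} we prove an Izumi inequality for pluricanonical forms, with an error term that is linear in $h_b$.
This is the main step.
In \S~\ref{sec proof} we deduce Theorem~\ref{thm main} and Corollary~\ref{cor szpiro}.
These proofs use neither boundedness nor the projectivity of the moduli space.
Theorem~\ref{thm lower} is proved in \S~\ref{sec examples}.

\subsection{Connections with other works}
Arakelov inequalities bound the CM degree from above \cite{VZ06,KT22}.
Slope inequalities and lower bounds for the CM degree of stable families are proved in \cite{CTV21,CPT25}.
Theorem~\ref{thm main} compares this degree with the singularities of the total space.

Han, Qi and Zhuang \cite{HQZ25} bound local volumes from below along a minimal model program of general type.
The step from a bound on the vanishing orders of a big linear series to a bound on local volumes, which we use in \S~\ref{sec proof}, follows their idea and that of \cite{Liu18}.
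For Izumi inequalities on a fixed model, see \cite{BFJ14}.
Our task is to control the constant when no resolution of the model is known.
Lemma~\ref{lem null} is a version over a curve of the geometric Nullstellensatz of Ein and Lazarsfeld \cite{EL99}.

For a non-rational stable surface with one T-singularity, Rana and Urz\'ua \cite{RU19} bound the index exponentially in $K^2$, without assuming smoothability.
See also \cite{ES20}.
Our examples are double covers of rational surfaces, and they are smoothable by a result of Hacking and Prokhorov \cite{HP10}.

Filipazzi and Inchiostro \cite{FI21} construct a proper moduli space of $\bQ$-stable pairs $(X;D)$, on which both $K_X$ and $D$ are $\bQ$-Cartier.
The indices of these divisors are bounded there by means of \cite{HMX18}, so not explicitly.
Remark~\ref{rem Qstable} explains how Theorem~\ref{thm main} applies to their families.

\section{Preliminaries}\label{sec prelim}

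\subsection{Terminology and conventions}
The ground field is $\bC$, and we use the language of \cite{KM98,Kol23}.
The letter $C$ denotes an effective constant depending only on $n$, which may change from line to line.
The letter $B$ denotes a smooth projective curve, and $K=\bC(B)$.
Once a point $b\in B$ is fixed, we write $R=\cO_{B,b}$, and $t$ is a uniformizer of $R$.

\subsection{Stable families}
A \emph{stable family} $f\colon(\cX,\Delta)\to B$ is a projective surjective morphism with connected fibers from a normal variety, such that $(\cX,\Delta+\cX_b)$ is log canonical for all $b$ and $K_{\cX/B}+\Delta$ is $f$-ample.
Its fibers are reduced, and $\Delta$ has no vertical components.
A stable family over $R$ is determined by its generic fiber \cite[Ch.~2]{Kol23}.
If the generic fiber is klt, then $(\cX,\Delta)$ is klt.

We say that $f$ is \emph{log smooth at $b$} if, near $\cX_b$, the morphism $f$ is smooth and $\Supp\Delta$ has relative simple normal crossings.
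The generic fiber is \emph{log smooth} if it is a simple normal crossing pair over $K$.

We will use the following case of the weak positivity theorem of Viehweg and Campana.

\begin{theorem}[{\cite[Theorem 1.1]{Fuj17}}]\label{thm wp}
Let $(W,\Delta_W)$ be a projective log canonical pair and let $g\colon W\to B$ be surjective.
If $m\ge1$ and $m(K_W+\Delta_W)$ is Cartier, then $g_*\cO_W(m(K_{W/B}+\Delta_W))$ is nef.
\end{theorem}

In particular, $K_{\cX/B}+\Delta$ is nef for every stable family.

\subsection{Normalized volumes}
Let $x$ be a closed point of a klt pair $(\cX,\Delta)$ of dimension $n+1$.
For a valuation $w$ centered at $x$, let $A_{\cX,\Delta}(w)$ be its log discrepancy, and let $\fa_r(w)\subset\cO_{\cX,x}$ be the ideal of functions of value at least $r$.
Then
\[
\vol(w)=\lim_{r\to\infty}\frac{\dim \cO_{\cX,x}/\fa_r(w)}{r^{n+1}/(n+1)!},\qquad
\hvol(x,\cX,\Delta)=\inf_w A_{\cX,\Delta}(w)^{n+1}\vol(w).
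\]
The infimum can be taken over divisorial valuations.
This follows from \cite[Theorem 27]{Liu18}, by considering divisors that compute log canonical thresholds of ideals.

\begin{theorem}[{\cite[Corollary 1.4]{XZ21}, see also \cite[\S~2.3]{HQZ25}}]\label{thm XZ}
The Cartier index at $x$ of a $\bQ$-Cartier Weil divisor on $\cX$ is at most $(n+1)^{n+1}/\hvol(x,\cX,\Delta)$.
\end{theorem}

\subsection{Weights}\label{sec weights}
Fix $b\in B$ and a variety $X$ of dimension $n$ over $K$.
A \emph{valuation over $b$} is a valuation $w=\ord_P/\ord_P(t)$, where $P$ is a prime divisor in the fiber over $b$ of a normal model of $X$.
For a rational section $s$ of $\omega_X^{\otimes m}$, we put
\[
\wt(s,w)\coloneqq\frac{\ord_P\big(s\otimes(dt/t)^{m}\big)+m}{\ord_P(t)}.
\]
Up to an additive constant, this is the weight function of \cite{MN15}.
It is invariant under generically finite pull-back, by the logarithmic ramification formula.
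A wedge product of logarithmic differentials has at most a simple pole along $P$, so
\begin{equation}\label{eq dlog}
\wt(dg_1\wedge\dots\wedge dg_n,w)\ge w(g_1)+\dots+w(g_n).
\end{equation}
Suppose that $X$ is the generic fiber of a stable family $(\cX,\Delta)$ and that $m(K_{\cX/B}+\Delta)$ is Cartier.
Let $w(s)$ be the value of $s$ as a section of this line bundle.
Then
\begin{equation}\label{eq psi}
\wt(s,w)=w(s)+m\psi(w),\qquad\text{where } \psi(w)\coloneqq A_{\cX,\Delta+\cX_b}(w)\ge0.
\end{equation}

\subsection{Polynomials on nef bundles}\label{sec poly}
Let $\cF$ be a nef vector bundle on $B$, let $g\colon\cV\to B$ be a surjective morphism from a projective variety, and let $\cM$ be a line bundle on $\cV$.
A \emph{polynomial on $\cF$ with values in $\cM$} is a section $P$ of $g^*\Sym^\bullet(\cF^\vee)\otimes\cM$.
It is the same as a map to $\cM$ from the pull-back of a finite sum of symmetric powers of $\cF$.
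We write the image of this map as $\fc(P)\otimes\cM$, where $\fc(P)\subset \cO_\cV$ is an ideal.

A sheaf on $\cV$ is \emph{positively generated} if it is a quotient of the pull-back of a nef bundle on $B$.
This property is preserved by sums, tensor products and quotients.
The sheaf $\fc(P)\otimes\cM$ is positively generated.
When $\cV=B$ and $P\neq0$, this gives
\begin{equation}\label{eq scalar}
\sum_{b\in B}\ord_b\fc(P)\le\deg\cM.
\end{equation}

Given $b$, we fix a basis of $\cF\otimes R$.
A \emph{general} $y\in\cF\otimes R$ means a general $\bC$-linear combination of this basis.
Let $w$ be a valuation over $b$.
In a finite-dimensional complex vector space of sections, $w$ takes its minimal value outside a proper subspace.
Hence
\begin{equation}\label{eq general}
w(P(y))=w(\fc(P))\quad\text{for general }y.
\end{equation}

\begin{Lemma}\label{lem null}
Assume that $\dim\cV=n+1$.
Let $H$ and $\cM$ be nef line bundles on $\cV$, with $H$ ample over $B$.
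Let $\fa\subset\cO_\cV$ be an ideal that is trivial on the generic fiber, and assume that $\fa\otimes\cM$ is positively generated.
Then there are integers $h_b(\fa)\ge0$, for $b\in B$, such that:
\begin{enumerate}
\item $w(\fa)\le h_b(\fa)$ for every valuation $w$ over $b$;
\item if $h_b(\fa)=0$, then $\fa$ is trivial along $\cV_b$; and
\item $\sum_b h_b(\fa)\le(\cM+H)^{n+1}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\sigma\colon W\to\cV$ be the normalized blow-up of $\fa$, and write $\fa\cO_W=\cO_W(-Z)$ with $Z=\sum c_PP$.
Let $h_b(\fa)$ be the largest $c_P$ with $P$ over $b$, or $0$ if $Z$ has no such component.
Near the fiber over $b$ we have $Z\le h_b(\fa)\operatorname{div}(t)$, which gives (1) and (2).

Put $M_1=\sigma^*(\cM+H)$ and $M_2=M_1-Z$.
The line bundle $\sigma^*\cM-Z$ is positively generated and $\sigma$-ample.
Therefore $M_2$ is nef, and it is ample over $B$.
Thus $M_2^n\cdot P\ge1$ for every component $P$ of $Z$, and
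\[
\sum c_P\le Z\cdot M_2^n\le Z\cdot\sum_{i=0}^nM_1^iM_2^{n-i}=M_1^{n+1}-M_2^{n+1}\le M_1^{n+1}.\qedhere
\]
\end{proof}

\subsection{Chow forms}\label{sec chow}
Let $\cE$ be a vector bundle on $B$, and let $H=\cO(1)$ on the bundle $\bP(\cE)$ of rank one quotients.
Let $V$ be a subvariety of the generic fiber of $\bP(\cE)$, of dimension $p$ and degree $e$, and let $\overline V$ be its closure.
The Chow form of $V$ is a polynomial on $\cE^{\oplus(p+1)}$ with values in a line bundle $\cH_V$ on $B$, and
\[
\deg\cH_V=H^{p+1}\cdot\overline V,
\]
see \cite[\S~1]{Zha96}.
It is homogeneous of degree $e$ in the wedge product of its arguments.
Evaluating it at $\sum_i(-1)^iT_i\,y_0\wedge\dots\wedge\widehat{y_i}\wedge\dots\wedge y_{p+1}$, we obtain a form
\[
F_V(T_0,\dots,T_{p+1})
\]
of degree $e$, whose coefficients are polynomials in $(y_0,\dots,y_{p+1})\in\cE^{\oplus(p+2)}$ with values in $\cH_V$.
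For general $y$, it is the reduced equation of the image of $V$ under $[y_0:\dots:y_{p+1}]$.

\section{The discriminant of a stable family}\label{sec disc}

In this section we construct the integers $h_b$.
Here and in \S~\ref{sec izumi}, the family $f\colon(\cX,\Delta)\to B$ is as in Theorem~\ref{thm main}.
We set $L=K_{\cX/B}+\Delta$, and we denote the generic fiber by $(X,\Delta_X)$.
We write $\Delta_X=\sum_{j=1}^ka_jD_j$, with $D_j$ prime and $0<a_j\le1-\frac1q$.

\subsection{An embedding of small degree}
The divisor $A=q(K_X+\Delta_X)$ is ample and Cartier, so $q^nv\ge1$.
By Koll\'ar's effective base point freeness theorem \cite{Kol93}, there is an integer $c\ge2$, depending only on $n$, such that $cA$ is free.
By Kawamata--Viehweg vanishing, the positive multiples of $cA$ have no higher cohomology.
Hence $(n+2)cA$ is very ample \cite[Example 1.8.22]{Laz04}.
We put
\[
\nu=(n+2)cq,\qquad \cE=f_*\cO_\cX(\nu L).
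\]
The Weil divisor $\nu L$ need not be Cartier.
Let $\cV\subset\bP(\cE)$ be the closure of $X$, and let $H=\cO(1)$.
Let $e$ be the degree of $X$ and let $e_j$ be the degree of $D_j$.
Finally, we set
\[
d=\max\Big\{2,\,e+\sum_je_j\Big\},\qquad \cH=\cH_X\otimes\bigotimes_j\cH_{D_j},\qquad\eta=\deg\cH.
\]
Notice that $k+1\le d$.

\begin{Lemma}\label{lem embed}
The bundle $\cE$ is nef.
Moreover, $d\le Cq^{n+1}v$ and $\eta\le Cq^{n+2}L^{n+1}$.
\end{Lemma}

\begin{proof}
Let $\rho\colon W\to\cX$ be a log resolution that is an isomorphism on the generic fiber and that resolves the map to $\cV$.
Let $\Delta_W$ be the sum of $\rho_*^{-1}\Delta$ and the reduced exceptional divisor.
Then $\cE$ is the direct image of $\cO_W(\nu(K_{W/B}+\Delta_W))$, so it is nef by Theorem~\ref{thm wp}.
It follows that $H$, $\cH_X$ and the $\cH_{D_j}$ are nef.

By the cone theorem, $K_X+(n+1)A$ is nef.
Since $\sum D_j\le q\Delta_X=A-qK_X$, we get $\sum D_j\cdot A^{n-1}\le(1+q(n+1))A^n$.
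This bounds $d$.

On $W$, the difference $\nu\rho^*L-H$ is represented by an effective vertical $\bQ$-divisor, and both terms are nef.
Thus $\deg\cH_X\le\nu^{n+1}L^{n+1}$ and $\sum_j\deg\cH_{D_j}\le q\nu^nL^n\cdot\Delta$.
Let $\epsilon=1/(q(n+1)+2)$.
Then $K_X+(1-\epsilon)\Delta_X=\frac{1-\epsilon}{q}A+\epsilon K_X$ is ample.
By Theorem~\ref{thm wp}, the divisor $K_{W/B}+(1-\epsilon)\rho_*^{-1}\Delta$ is pseudo-effective.
Intersecting it with $(\rho^*L)^n$, we obtain $\epsilon L^n\cdot\Delta\le L^{n+1}$.
This bounds $\eta$.
\end{proof}

\subsection{Jacobians and branch points}
Let $y=(y_0,\dots,y_{n+1})\in\cE^{\oplus(n+2)}$.
With the notation of \S~\ref{sec chow}, we write
\[
F=F_X(T_0,\dots,T_{n+1}),\qquad G_j=F_{D_j}(T_0,\dots,T_n),\qquad J=\partial F/\partial T_{n+1}.
\]
For a subset $I\subset\{1,\dots,k\}$ with $|I|\le n+1$, we define
\[
P_I=\begin{cases}
J&\text{if }I=\emptyset,\\
\det(\partial G_j/\partial T_i)_{j\in I,\ 1\le i\le|I|}&\text{if }1\le|I|\le n,\\
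0&\text{if }|I|=n+1.
\end{cases}
\]
We now substitute for $T_i$ the section $y_i$ of $H$.
Then $G_j$ and $P_I$ become polynomials on $\cE^{\oplus(n+2)}$ with values in line bundles on $\cV$, and we can define the ideals
\[
\fa_I=\fc(P_I)+\sum_{j\in I}\fc(G_j)\subset\cO_\cV.
\]

\begin{Lemma}\label{lem ideals}
The ideal $\fa_I$ is trivial on $X$, and $\fa_I\otimes H^{\otimes d}\otimes\cH$ is positively generated.
\end{Lemma}

\begin{proof}
Each of $P_I$ and $G_j$ takes values in the product of $H^{\otimes i}$, for some $0\le i\le d$, with some of the factors of $\cH$.
As $H$ and all the factors of $\cH$ are positively generated, the second claim follows.

Let $x$ be a geometric point of $X$, and choose $y$ general with respect to $x$.
Then $\pi=[y_0:\dots:y_n]$ is \'etale at $x$.
The projection of $X$ to $\{F=0\}\subset\bP^{n+1}$ is an isomorphism over a neighborhood of the image of $x$.
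Thus $J(x)\ne0$.
If $x\notin D_j$, then $\pi(x)\notin\pi(D_j)$, so $G_j(x)\neq0$.
If $x\in D_j$, then $x$ is the only point of $D_j$ over $\pi(x)$, so $G_j$ is a local equation of $D_j$ at $x$.
Hence, if $x$ lies on $D_j$ for all $j\in I$, the normal crossing condition gives $|I|\le n$ and $P_I(x)\ne0$.
\end{proof}

We need one more polynomial, which measures the distance between branch points.
Assume that $e\ge2$, and let $\delta(T)$ be the discriminant of $F(1,T,0,\dots,0,T_{n+1})$ with respect to $T_{n+1}$.
Its degree in $T$ is $e(e-1)$, and its coefficients take values in $\cH_X^{\otimes(2e-2)}$.
For generic $y$, write $\delta=a\prod_{i=1}^r(T-\xi_i)^{m_i}$ with the $\xi_i$ distinct, and set
\begin{equation}\label{eq theta}
\Theta=a^{2r-2}\,m_1\cdots m_r\prod_{i<j}(\xi_i-\xi_j)^2.
\end{equation}
This is $a^{2r-2}$ times the sum of the squared Vandermonde determinants of all $r$-element subsets of the roots, listed with multiplicity.
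So it is a form of degree $2r-2$ in the coefficients of $\delta$.
Therefore $\Theta$ is a nonzero polynomial on $\cE^{\oplus(n+2)}$ with values in $\cH_X^{\otimes(2e-2)(2r-2)}$.
Formula \eqref{eq theta} remains valid for every $y$ with $a(y)\ne0$ and $\Theta(y)\ne0$.
If $e=1$, we put $\Theta=1$.

\begin{Def}
For $b\in B$, let $h_b$ be the largest of the integers $\ord_b\fc(\Theta)$ and $h_b(\fa_I)$, where $|I|\le n+1$.
\end{Def}

\begin{Prop}\label{prop disc}
We have $\sum_bh_b\le Cd^{2n+2}\eta$.
If $h_b=0$, then $f$ is log smooth at $b$.
\end{Prop}

\begin{proof}
By \eqref{eq scalar}, we have $\sum_b\ord_b\fc(\Theta)\le4d^3\eta$.
By Lemmas \ref{lem null} and \ref{lem ideals},
\[
\sum_bh_b(\fa_I)\le\big((d+1)H+\cH\big)^{n+1}\cdot\cV\le(n+2)(d+1)^{n+1}\eta.
\]
There are at most $d^{n+1}$ sets $I$, so the first claim follows.

Assume that $h_b=0$.
Let $x\in\cV_b$ be a closed point, and choose $y$ general.
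The projection $\cV_R\to\{F=0\}\subset\bP^{n+1}_R$ is finite and birational.
As $J(x)\ne0$, its target is \'etale over $\bP^n_R$ at the image of $x$, and in particular normal there.
Hence $\cV_R\to\bP^n_R$ is \'etale at $x$.
Let $I$ be the set of $j$ such that $\fc(G_j)$ vanishes at $x$.
Then $G_j(x)\ne0$ for $j\notin I$.
Since all the ideals $\fa_{I'}$ are trivial at $x$, we have $|I|\le n$ and $P_I(x)\ne0$.
Thus, near $x$, the divisor $\prod G_j=0$ has relative simple normal crossings, and it contains the closure of $\Supp \Delta_X$.

It follows that $\cV_R$, with the closure of $\Delta_X$, is log smooth over $R$.
Its special fiber is connected, hence irreducible.
So its log canonical divisor is $\bQ$-linearly equivalent to $\frac1\nu H$, as this holds on $X$.
It is therefore a stable family, and it coincides with $(\cX_R,\Delta_R)$.
\end{proof}

\section{An Izumi inequality for pluricanonical forms}\label{sec izumi}

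We now fix $b\in B$, and we write $h=h_b$.
Let $m$ be a positive multiple of $q$ such that $mL$ is Cartier and $f$-very ample, and put
\[
\Lambda_m=H^0(\cX_R,mL).
\]
This section is devoted to the following estimate, in which $\psi$ is as in \eqref{eq psi}.

\begin{Prop}\label{prop izumi}
For every valuation $w$ over $b$ and every $s\in\Lambda_m\setminus t\Lambda_m$, we have
\[
w(s)\le3qd^4\,m\,\big(h+\psi(w)\big).
\]
\end{Prop}

We have no control on the model $\cX$, so we compare it with $\bP^n_R$ through a projection adapted to $w$.
Let $\Sigma$ be the finite set consisting of $w$ and of the valuations $\ord_P$, where $P$ is a component of $\cX_b$.
We choose a general $y\in\cE^{\oplus(n+2)}\otimes R$, so that:
\begin{itemize}
\item $\pi=[y_0:\dots:y_n]\colon\cV_R\to\bP^n_R$ is finite of degree $e$, and $X$ is birational to $\{F=0\}$;
\item $\ord_b\Theta(y)\le h$; and
\item for every $u\in\Sigma$ we have $u(y_0)=0$, and \eqref{eq general} holds for $u$ and all the $G_j$ and $P_I$.
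\end{itemize}
Values of sections of powers of $H$ are always computed on the model $\cV_R$.
We trivialize $\cH_X$ and the $\cH_{D_j}$ over $R$.
Then $F$ and the $G_j$ have coefficients in $R$, so $J$ and the $G_j$ have non-negative values.

For a valuation $u$ over $b$, let $\alpha(u)\ge0$ be the log discrepancy of its restriction to $K(\bP^n)$ with respect to the pair $(\bP^n_R,\{t=0\})$.
We define
\[
\beta(u)=\alpha(u)-u(J)-\sum_ja_ju(G_j).
\]
Notice that $\beta(u)\le\alpha(u)$.

\begin{Lemma}\label{lem beta}
For every $u\in\Sigma$, we have $\beta(u)\ge\frac1q\alpha(u)-2dh$.
\end{Lemma}

\begin{proof}
Put $z_i=y_i/y_0$.
Then $u(z_i)\ge0$ and $\alpha(u)=\wt(dz_1\wedge\dots\wedge dz_n,u)$.
Let $I$ be the set of $j$ with $u(G_j)>h$.
Recall that $u(\fa_{I'})\le h$ whenever $|I'|\le n+1$.
This forces $|I|\le n$, $u(P_I)\le h$ and $u(J)\le h$.

If $I$ is not empty, we dehomogenize the $G_j$ and consider the form
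\[
\bigwedge_{j\in I}dG_j\wedge dz_{|I|+1}\wedge\dots\wedge dz_n=\pm P_I\,dz_1\wedge\dots\wedge dz_n.
\]
By \eqref{eq dlog}, we have $\sum_{j\in I}u(G_j)\le\alpha(u)+h$.
In all cases, it follows that $\sum_{j=1}^ku(G_j)\le\alpha(u)+(k+1)h$.
Since $a_j\le1-\frac1q$, we get $\beta(u)\ge\frac1q\alpha(u)-(k+2)h$, and $k+2\le2d$.
\end{proof}

Let $w_1,\dots,w_N$ be the extensions to $K(X)$ of the Gauss valuation $\ord_{\{t=0\}}$ of $K(\bP^n)$.
They are valuations over $b$, and $\alpha(w_i)=0$.
For a nonzero $\varphi\in H^0(X,H^{\otimes l})$, we put $\mu(\varphi)=\min_iw_i(\varphi)$.

The characteristic polynomial of $\varphi$ with respect to $\pi$ has the form $Z^e+c_1Z^{e-1}+\dots+c_e$, where $c_i\in K[y_0,\dots,y_n]$ is a form of degree $il$.
The values of its roots, with respect to an extension of the Gauss valuation, are the numbers $w_i(\varphi)$.

\begin{Lemma}\label{lem sheets}
We have $\max_iw_i(\varphi)\le\mu(\varphi)+le^2h$.
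\end{Lemma}

\begin{proof}
We may assume that $e\ge2$.

{\bf Step 1:} We reduce to a curve.

Let $\ell\subset\bP^n$ be a general line defined over $\bC$, with a general coordinate $T$.
By Bertini's theorem, $X_\ell=X\cap\pi^{-1}(\ell)$ is a smooth and geometrically connected curve.
Restriction to $\ell$ does not change the Gauss values of the $c_i$.
Hence the $w_i(\varphi)$ are also the values of $\varphi$ at the points of the Berkovich curve $X_\ell^{\rm an}$ lying over the Gauss point of $\ell^{\rm an}$.
Here we work over the completed algebraic closure of $\bC(\!(t)\!)$, with valuation $\val$.

The choice of $\ell$ and $T$ amounts to replacing $y_0,\dots,y_n$ by general linear combinations.
This preserves the inequality $\ord_b\Theta(y)\le h$.
The cover $X_\ell\to\ell$ is \'etale away from the roots $\xi_i$ of $\delta$.
As $T$ is general, we have $\val(\xi_i)\ge0$.
As $\delta$ has coefficients in $R$, formula \eqref{eq theta} gives
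\[
\sum_{i<j}\val(\xi_i-\xi_j)\le h.
\]

{\bf Step 2:} We join the points over the Gauss point by short paths.

For $i\ne j$, consider the segment in $\ell^{\rm an}$ from the Gauss point to the point of the smallest closed disc containing $\xi_i$ and $\xi_j$.
Its length is $\val(\xi_i-\xi_j)$.
Let $\Gamma$ be the union of the Gauss point and of these segments.
It is a tree of total length at most $h$.

Every component of $\ell^{\rm an}\setminus\Gamma$ is an open disc containing at most one branch point.
In residue characteristic zero, a connected finite cover of such a disc with at most one branch point is a Kummer cover, hence an open disc \cite[\S~6.3]{Ber93}.
An open disc has a single boundary point, so a simple path with endpoints outside of it cannot enter it.
Since $X_\ell^{\rm an}$ is path connected, the graph $\pi^{-1}(\Gamma)$ is connected.
The map $\pi$ has degree $e$ and multiplies the length of each edge by a positive integer.
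So $\pi^{-1}(\Gamma)$ has total length at most $eh$.

{\bf Step 3:} We bound the slopes.

By the slope formula \cite[Theorem 5.15]{BPR13}, the function $u\mapsto u(\varphi)$ on $X_\ell^{\rm an}$ is piecewise affine.
Its Laplacian is the difference of two positive measures of mass $le$, supported respectively on the zeros of $\varphi$ and over the Gauss point.
Integrating the Laplacian over a superlevel set shows that every slope has absolute value at most $le$.
Together with Step 2, this proves the claim.
\end{proof}

\begin{Lemma}\label{lem phi}
Assume that $\mu(\varphi)\ge0$.
Then, for every valuation $u$ over $b$,
\[
\mu(\varphi)\le u(\varphi)\le e\mu(\varphi)+le^3h+le\,\alpha(u).
\]
\end{Lemma}

\begin{proof}
The Gauss value of $c_i$ is at least $i\mu(\varphi)$.
Hence $u(c_i)\ge i\mu(\varphi)$, and the characteristic equation gives $u(\varphi)\ge\mu(\varphi)\ge0$.
The same equation, written as $c_e=-\varphi(\varphi^{e-1}+\dots+c_{e-1})$, then gives $u(\varphi)\le u(c_e)$.

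Write $c_e=t^\gamma c'$, where $c'$ has coefficients in $R$ and is nonzero modulo $t$.
By Lemma~\ref{lem sheets}, $\gamma\le e(\mu(\varphi)+le^2h)$.
If $l=0$, then $c'$ is a unit and we are done.
Otherwise, a hypersurface of degree $le$ in $\bP^n$ has log canonical threshold at least $1/(le)$.
By inversion of adjunction, the pair $(\bP^n_R,\{t=0\}+\frac1{le}\operatorname{div}c')$ is log canonical.
This means that $u(c')\le le\,\alpha(u)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop izumi}]
Let $\Omega=\sum_{i=0}^n(-1)^iy_i\,dy_0\wedge\dots\wedge\widehat{dy_i}\wedge\dots\wedge dy_n$.
Up to a twist by $\cO(n+2-e)$, the form $\Omega/J$ generates the dualizing sheaf of the hypersurface $\{F=0\}$.
On the normalization $X$, it has poles along the conductor and no zeros.
Moreover, $G_j$ vanishes along $D_j$.
Thus every nonzero $s\in\Lambda_m$ can be written as
\[
s=\frac{\varphi_s}{J^m\prod_jG_j^{ma_j}}\,\Omega^m,\qquad\varphi_s\in H^0(X,H^{\otimes l}),
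\]
with $l=m(e-n-2+\sum a_je_j)\le md$.
Computing the weight of $s$ in two ways, we find
\begin{equation}\label{eq compare}
u(s)+m\psi(u)=u(\varphi_s)+m\beta(u)
\end{equation}
for every valuation $u$ over $b$.
We apply this identity four times.

First, take $u=w_i$.
The left-hand side is non-negative and $\beta(w_i)\le0$.
So $\mu(\varphi_s)\ge0$ for every nonzero $s\in\Lambda_m$, and Lemma~\ref{lem phi} applies to $\varphi_s$.

Second, take $u=w$ and a section with $w(s)=0$, which exists since $mL$ is $f$-very ample.
We obtain $\psi(w)\ge\beta(w)$.
By Lemma~\ref{lem beta},
\[
\alpha(w)\le q\big(\psi(w)+2dh\big).
\]

Third, let $s\in\Lambda_m\setminus t\Lambda_m$.
Since $\cX_b$ is reduced, $s$ does not vanish along some component $P$ of $\cX_b$.
For $u=\ord_P$, the left-hand side of \eqref{eq compare} is zero.
By Lemmas \ref{lem phi} and \ref{lem beta},
\[
\mu(\varphi_s)\le\ord_P(\varphi_s)=-m\beta(\ord_P)\le2mdh.
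\]

Last, take the same $s$ and $u=w$.
Using $\psi(w)\ge0$, $\beta(w)\le\alpha(w)$ and Lemma~\ref{lem phi}, we get
\[
\frac{w(s)}m\le\frac{w(\varphi_s)}m+\alpha(w)\le(2d^2+d^4)h+(d^2+1)\,q\big(\psi(w)+2dh\big).
\]
As $d\ge2$, the right-hand side is at most $3qd^4(h+\psi(w))$.
\end{proof}

\section{The Szpiro inequality}\label{sec proof}

We now turn Proposition~\ref{prop izumi} into a bound on the thickness.

\begin{proof}[Proof of Theorem \ref{thm main}]
Let $b\in S$, so that $h_b\ge1$ by Proposition~\ref{prop disc}.
Let $x\in\cX_b$ be a closed point, and let $w$ be a divisorial valuation centered at $x$, normalized by $w(t)=1$.
Its log discrepancy is $A_w\coloneqq A_{\cX,\Delta}(w)=1+\psi(w)$.
Put $\theta=3qd^4h_bA_w$.
By Proposition~\ref{prop izumi}, we have $w(s)\le m\theta$ for all $s\in\Lambda_m\setminus t\Lambda_m$.

We trivialize $mL$ at $x$ and regard $\Lambda_m$ as a submodule of $\cO_{\cX,x}$.
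For every integer $j\ge1$, we then have $\Lambda_m\cap\fa_{m\theta+j}(w)\subset t^j\Lambda_m$.
Hence
\[
\dim\cO_{\cX,x}/\fa_{m\theta+j}(w)\ge j\operatorname{rank}\Lambda_m=j\left(\frac{v\,m^n}{n!}+O(m^{n-1})\right).
\]
Taking $j=\lceil m\theta\rceil$ and letting $m\to\infty$, we get
\[
\vol(w)\ge\frac{(n+1)v}{2^{n+1}\theta^n}\ge\frac{v}{(2\theta)^n}.
\]
Since $A_w\ge1$, it follows that $A_w^{n+1}\vol(w)\ge v\,(6qd^4h_b)^{-n}$.
This bound depends neither on $w$ nor on $x$.
Recalling that $q^nv\ge1$, we conclude that
\[
\tau(b)\le Cq^2d^4h_b.
\]
We now sum over $b\in S$ and apply Proposition~\ref{prop disc} and Lemma~\ref{lem embed}:
\[
\sum_{b\in S}\tau(b)\le Cq^2d^{2n+6}\eta\le Cq^{n+4}(q^{n+1}v)^{2n+6}L^{n+1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor szpiro}]
Since $\chi>0$, there is a finite cover $B'\to B$ that is \'etale over $B\setminus S$ and has sufficiently divisible ramification indices over $S$.
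Let $S'$ be the reduced preimage of $S$.
The pulled back family has a semistable model $f'\colon\cY\to B'$ that is smooth over $B'\setminus S'$, and whose relative canonical model is $\cX\times_BB'$.
The Arakelov inequality of \cite{VZ06} states that, whenever the sheaf on the left is nonzero,
\[
\frac{\deg f'_*\omega_{\cY/B'}^{\otimes m}}{\operatorname{rank}f'_*\omega_{\cY/B'}^{\otimes m}}\le\frac{nm}2\deg(K_{B'}+S').
\]
Letting $m\to\infty$ and dividing by the degree of the cover, we obtain $K_{\cX/B}^{n+1}\le\frac{n(n+1)}2v\chi$.
The claims now follow from Theorem~\ref{thm main} with $q=1$, and from Theorem~\ref{thm XZ}.
\end{proof}

\begin{Example}\label{ex sharp}
Consider the pencil in $\bP^{n+1}$ spanned by a union of $n+3$ general hyperplanes and a general hypersurface of degree $n+3$.
It is a stable family over $\bP^1$, with a point of the form $x_0\cdots x_n=t$.
The base change $t\mapsto t^k$ multiplies the CM degree by $k$, and it produces the singularity $x_0\cdots x_n=t^k$.
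This is the quotient of $\bC^{n+1}$ by a group of order $k^n$ without reflections.
Its normalized volume is $(n+1)^{n+1}/k^n$ by \cite[Theorem 1.3]{XZ21}, so $\tau(0)\ge k$.
Hence, for any $\epsilon>0$ and any choice of the constant, Theorem~\ref{thm main} fails with $\tau^{1+\epsilon}$ in place of $\tau$.
\end{Example}

\begin{Remark}\label{rem Qstable}
Let $(\cX;\cD)\to B$ be a family of $\bQ$-stable pairs with reduced boundary and log smooth generic fiber.
By \cite[\S~2]{FI21}, there is an integer $q$, depending only on $n$ and on the volume of $K_{\cX_b}+\cD_b$, such that $(\cX,(1-\frac1q)\cD)\to B$ is stable.
Theorem~\ref{thm main} applies to this family.
By Theorem~\ref{thm XZ}, it bounds the local Cartier indices of $K_\cX$, of $\cD$, and of every other $\bQ$-Cartier Weil divisor on $\cX$.
The bound is effective in terms of $q$, but we do not bound $q$.
\end{Remark}

\section{Stable limits of large index}\label{sec examples}

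In this last section we prove Theorem~\ref{thm lower}.
The point is to place many singularities of large index on a rational surface that has an ample Cartier divisor of small degree.

Recall that a \emph{Wahl singularity} is a cyclic quotient singularity $\frac1{r^2}(1,ra-1)$, with $0<a<r$ coprime.
It has index $r$ and admits a $\bQ$-Gorenstein smoothing.
The exceptional locus of its minimal resolution is a chain of $\ell$ rational curves with self-intersections $-b_1,\dots,-b_\ell$, and $\ell$ is called its \emph{length}.
These chains are obtained from $[4]$ by repeatedly replacing $[b_1,\dots,b_\ell]$ with $[2,b_1,\dots,b_\ell+1]$ or $[b_1+1,\dots,b_\ell,2]$, see \cite[Proposition 3.11]{KSB88}.
On the pair $(a,r-a)$, these operations add one entry to the other.
Consequently, $\sum(b_i-2)=\ell+1$, and $\ell+1$ is the sum of the partial quotients in the regular continued fraction of $a/r$.

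\begin{Prop}\label{prop surfaces}
Given $k\ge1$ Wahl singularities of length at most $\ell$, there is a smoothable normal stable surface $X$ whose singularities are two copies of each of them, and such that
\[
K_X^2\le100\,k\,(\ell+3)^3.
\]
\end{Prop}

\begin{proof}
Let $\ell_1,\dots,\ell_k$ be the lengths, and put $m=2k(\ell+1)$.

{\bf Step 1:} We place the chains in the fibers of a ruled surface.

Let $\sigma_\infty$ be the negative section of the Hirzebruch surface $\bF_m$, and let $\Phi$ be a general fiber.
We use coordinates $(x,y)$ in which the sections disjoint from $\sigma_\infty$ are the graphs $y=g(x)$ of the polynomials of degree at most $m$.
Fix distinct points $x_1,\dots,x_k\in\bC$.

For each $j$, let $\Gamma_1$ be the fiber $x=x_j$.
For $1\le i<\ell_j$, blow up the point where $\Gamma_i$ meets the strict transform of $y=0$, and call the exceptional curve $\Gamma_{i+1}$.
The fiber becomes a reduced chain with self-intersections $-1,-2,\dots,-2,-1$, or a single curve of self-intersection $0$ if $\ell_j=1$.
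The function $y/(x-x_j)^{i-1}$ is a coordinate on $\Gamma_i$.
Next, blow up distinct points of each $\Gamma_i$ with coordinate in $\bC^*$, until the chain has the self-intersections of the $j$-th singularity.
This takes $\sum(b_i-2)+2=\ell_j+3$ blow-ups, whose exceptional curves we call \emph{leaves}.

Let $\widetilde Y$ be the resulting surface.
We have made at most $m$ blow-ups, and the total transform of each exceptional curve is contained in a fiber.
Since $-K_{\bF_m}\sim2\sigma_\infty+(m+2)\Phi$, the class of $-K_{\widetilde Y}-(2\sigma_\infty+2\Phi)$ is effective.
Thus $-K_{\widetilde Y}$ is big.

{\bf Step 2:} We contract the chains with a divisor of small degree.

Consider the leaf over the point of $\Gamma_i$ with coordinate $\lambda$.
The strict transform of the graph of $g$ meets this leaf if
\[
g\equiv\lambda(x-x_j)^{i-1}\pmod{(x-x_j)^i}.
\]
In that case it misses the chain, because it is a section.
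It also passes through exactly $i\le\ell$ of the blown-up points over $x_j$.
As $m>k\ell$, the Chinese remainder theorem lets us prescribe one leaf in each of the $k$ fibers.
So we can find smooth rational sections $\sigma_1,\dots,\sigma_{\ell+3}\subset\widetilde Y$, disjoint from the chains, such that every leaf meets one of them.
They satisfy $\sigma_i^2\ge m-k\ell>0$ and $\sigma_i\cdot\sigma_j\le m$.

On a rational surface, a smooth rational curve of non-negative self-intersection moves in a free linear system.
Hence $M=\sigma_1+\dots+\sigma_{\ell+3}+\Phi$ is free.
The only curves on which it is trivial are those of the chains.
It therefore defines a birational contraction $\widetilde Y\to Y$ onto a normal surface with exactly the given singularities.
It descends to an ample and free Cartier divisor on $Y$, still denoted by $M$, and
\[
M^2\le m(\ell+3)^2+2(\ell+3)\le2k(\ell+3)^3.
\]
On $\widetilde Y$, the divisor $10M$ is a sum of nef smooth rational curves.
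Adding them one at a time, and starting from $H^1(\cO_{\widetilde Y})=0$, we get $H^1(\widetilde Y,10M)=0$.
Thus $H^1(Y,10M)=0$.

{\bf Step 3:} We take a double cover.

Let $X\to Y$ be the double cover branched along a general member of $|10M|$.
This curve is smooth and avoids the singular points, so $X$ has the required singularities.
By the cone theorem, $K_Y+4M$ is nef.
Hence $K_X$, which is the pull-back of $K_Y+5M$, is ample.
Since $-K_Y$ is big, we have $0<(K_Y+5M)\cdot M\le5M^2$.
The Hodge index theorem gives
\[
K_X^2=2(K_Y+5M)^2\le50M^2\le100k(\ell+3)^3.
\]

By \cite[Proposition 3.1]{HP10}, a projective surface with T-singularities and big anticanonical divisor has a $\bQ$-Gorenstein smoothing.
This applies to $Y$.
The line bundle $M$ extends to the smoothing because $H^2(Y,\cO_Y)=0$, and the branch curve extends because $H^1(Y,10M)=0$.
The double cover of this family is a $\bQ$-Gorenstein deformation of $X$ whose general fiber is smooth and canonically polarized.
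\end{proof}

To choose the singularities, we use a classical counting argument that goes back to Korobov.

\begin{Lemma}\label{lem prime}
For every prime $p$, there is a Wahl singularity of index $p$ and length $O((\log p)^2)$.
\end{Lemma}

\begin{proof}
Put $T=5(1+\log p)$.
Suppose that $a/p$ has a partial quotient that is at least $T$.
The preceding convergent provides integers $x$ and $y$ with
\[
1\le x<p,\qquad y\ne0,\qquad xa\equiv y\pmod p,\qquad x|y|\le p/T.
\]
Each such pair determines $a$, and the number of pairs is at most $2\frac pT(1+\log p)<p-1$.
So, for some $0<a<p$, all the partial quotients of $a/p$ are smaller than $T$.
There are $O(\log p)$ of them, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm lower}]
Taking the product with $n-2$ curves of genus two preserves smoothability and Cartier indices, and it multiplies the volume by a constant depending only on $n$.
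So it is enough to construct surfaces.

For (1), we apply Proposition~\ref{prop surfaces} to the singularities given by Lemma~\ref{lem prime}, one for each prime $p\le P$.
By Chebyshev's estimates, $k=O(P/\log P)$, and so $K_X^2=O(P(\log P)^5)$.
The Cartier index of $X$ is $\prod_{p\le P}p$, which is at least $\exp(c'P)$ for an absolute constant $c'>0$.
We conclude by taking for $P$ a small constant multiple of $v/(\log v)^5$.

For (2), we take $k=1$ and the Wahl singularity of length $\ell$ for which $a$ and $r-a$ are consecutive Fibonacci numbers.
Its index satisfies $r\ge\big(\frac{1+\sqrt5}2\big)^\ell$, while $K_X^2\le100(\ell+3)^3$.
Choosing for $\ell$ a small constant multiple of $v^{1/3}$ gives the first claim.

Now let $\cX\to B$ be a generically smooth stable family whose fiber over $b$ is the resulting $n$-fold.
Then $K_\cX$ has index at least $r$ at some point of $\cX_b$, so $\tau(b)\ge r^{1/n}$ by Theorem~\ref{thm XZ}.
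By Theorem~\ref{thm main},
\[
K_{\cX/B}^{n+1}\ge\frac{r^{1/n}}{Cv^{2n+6}}.
\]
For large $v$, this gives the second claim after decreasing $c$.
\end{proof}

\end{document}
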